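\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\term}[1]{\textbf{\textit{#1}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Convex sets in unbounded and minimal topologies]
{Convex sets in unbounded and minimal topologies: a compact convex set which is not an absolute retract}
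\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Vector lattice, unbounded topology, minimal topology, convergence in measure, compact convex set, absolute retract, quasi-Banach space.}
\subjclass[2020]{Primary: 46A55, 54C55. Secondary: 46A16, 46A40, 57N17}

\begin{abstract}
Minimal topologies on vector lattices, such as convergence in measure, are rarely locally convex. We ask whether their convex sets still obey the theorems of Dugundji and Keller. Our main result is that $L_0[0,1]$ contains an infinite-dimensional compact convex set which is not an absolute retract, and so is not homeomorphic to the Hilbert cube. This solves the AR problem for compact convex sets in the negative. The same set is compact in every $L_p$ with $0<p<1$. We also find, for each $0<p<1$, a closed subspace of $\ell_p$ which is not an absolute retract, so the Anderson--Kadec theorem fails for quasi-Banach spaces. Both constructions start from Cauty's metric linear space. In the other direction, if $\tau$ is Hausdorff and locally convex-solid then every metrizable convex set is an absolute retract in the unbounded topology $u\tau$. When $\tau$ is also Lebesgue, this property passes to the completion of $u\tau$ exactly when the lattice is atomic.
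\end{abstract}

\maketitle

\section{Preliminaries}

Scalars are real, vector lattices are Archimedean, and convex sets are non-empty. Our terminology for vector lattices is that of \cite{AB}. Given a locally solid topology $\tau$ on a vector lattice $X$, the sets $\{x:\abs{x}\wedge u\in U\}$, with $u\in X_+$ and $U$ a solid $\tau$-neighbourhood of zero, are a base at zero for the \term{unbounded topology} $u\tau$. A Hausdorff locally solid topology is \term{minimal} if there is no strictly coarser one. Taylor showed that when $\tau$ is Hausdorff and Lebesgue, $u\tau$ is the only minimal topology on $X$, and that its completion is the universal completion $X^u$ with its own minimal topology; see \cite{Tay} Theorems 5.2, 5.5 and 6.4. For $X=L_1[0,1]$ this completion is $L_0[0,1]$ with convergence in measure. By \cite{Tay} Lemma 7.4, a minimal topology is locally convex precisely when the lattice is atomic. It is therefore natural to ask how much of the topology of convex sets is left in the remaining cases.

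A \term{metric linear space} is a metrizable topological vector space. Its topology is given by an \term{$F$-norm} $\norm{\cdot}$, which is subadditive and which we always choose so that $\norm{tx}\le\norm{x}$ for $\abs{t}\le1$. On $L_p$, $0<p<1$, we use the $F$-norm $[f]_p=\int\abs{f}^p$. A metrizable space $C$ is an \term{absolute retract} (or \term{AR}) if every continuous map into $C$ from a closed subset of a metrizable space extends continuously to that space. Following Klee \cite{Klee}, a convex subset $C$ of a Hausdorff topological vector space is \term{admissible} if for every compact $A\subseteq C$ and every neighbourhood $V$ of zero there is a continuous $f\colon A\to C$, whose range spans a finite-dimensional space, with $f(a)-a\in V$ for all $a\in A$.

In a locally convex space every convex set is admissible (Schauder), every metrizable convex set is an AR (Dugundji), and every infinite-dimensional metrizable compact convex set is homeomorphic to the Hilbert cube (Keller). Every separable infinite-dimensional Fr\'echet space is homeomorphic to $\ell_2$ (Anderson and Kadec). The last three theorems can be found in \cite{BP}. In 1994 Cauty \cite{Cauty} showed that local convexity cannot simply be dropped:

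\begin{theorem}[Cauty]\label{cauty}
Some $\sigma$-compact metric linear space is not an AR.
\end{theorem}

His example is a linear space carrying a topology made for the purpose. It does not decide the following two questions, which, as far as we know, have remained open. For their history see \cite{West}, \cite{Kalton} and \cite{BCZ}.

\begin{question}\label{Q1}
Is every compact convex subset of a metric linear space an AR? Is it homeomorphic to the Hilbert cube when it is infinite-dimensional?
\end{question}

\begin{question}\label{Q2}
Is every separable infinite-dimensional quasi-Banach space an AR? Is it homeomorphic to $\ell_2$?
\end{question}

Theorem~\ref{main} answers Question~\ref{Q1} negatively inside $L_0[0,1]$, and Theorem~\ref{subspace} answers Question~\ref{Q2} negatively inside $\ell_p$. Theorem~\ref{positive} shows that no such example is found in $(X,u\tau)$ when $\tau$ is locally convex-solid. The two sides are combined in Theorem~\ref{dichotomy}.

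\section{Basic results on admissible sets}

The facts in this section are known. We prove them in the form in which they will be used. All partitions of unity are continuous.

\begin{lemma}\label{approx}
Let $C$ be a convex subset of a metric linear space, and suppose that $C$ is admissible or is an AR. Let $D$ be dense in $C$, let $A\subseteq C$ be compact and let $\eta>0$. There are $y_1,\dots,y_l\in D$ and a partition of unity $t_1,\dots,t_l$ on $A$ such that $\norm{\sum_jt_j(a)y_j-a}<\eta$ for all $a\in A$. In particular, a convex AR is admissible.
\end{lemma}

\begin{proof}
There are a compact subset $P$ of some $\R^n$ and continuous maps $f\colon A\to P$ and $g\colon P\to C$ with $\norm{g(f(a))-a}<\eta/2$ on $A$. For admissible $C$ this is the definition. If $C$ is an AR, embed $A$ in $[0,1]^{\mathbb N}$, extend the inclusion $A\to C$ to a continuous $g\colon[0,1]^{\mathbb N}\to C$, and let $f$ be the projection onto the first $n$ coordinates, with $n$ large.

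Put $\gamma=\eta/(4n+4)$. Cover $P$ by finitely many non-empty open sets $O_j$ so that each $g(O_j)$ has diameter less than $\gamma$ and no point lies in more than $n+1$ of the $O_j$. Take a subordinate partition of unity $(s_j)$, and take $y_j\in D$ within $\gamma$ of a point of $g(O_j)$. Then $\norm{\sum_js_j(z)y_j-g(z)}\le2\gamma(n+1)=\eta/2$ for $z\in P$. Set $t_j=s_j\circ f$.
\end{proof}

Recall from \cite{Dob} that a $\sigma$-compact convex subset $C$ of a metric linear space is an AR provided that every continuous map into $C$ from a closed subset of a \emph{compact} metric space extends continuously to that space. This gives the only consequence of Theorem~\ref{cauty} that we need.

\begin{proposition}\label{nonadm}
There are a metric linear space $E$, a compact set $M\subseteq E$ and $\eta_0>0$ with the following property: if $f\colon M\to E$ is continuous and its range spans a finite-dimensional space, then $\norm{f(x)-x}\ge\eta_0$ for some $x\in M$.
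\end{proposition}

\begin{proof}
Let $E$ be the space in Theorem~\ref{cauty}, and suppose that it is admissible. Let $A$ be a non-empty closed subset of a compact metric space $T$, and let $f\colon A\to E$ be continuous. Choose continuous maps $f_n\colon A\to E$, each with values in a finite-dimensional subspace, so that $\norm{f_n-f}<2^{-n}$ on $A$. By Tietze's theorem, $f_1$ extends to $g_0\colon T\to E$ and $f_{n+1}-f_n$ extends to $g_n\colon T\to E$. After multiplication by a Urysohn function we may assume, for $n\ge1$, that $\norm{g_n}\le2^{1-n}$ on $T$ and that $g_n$ vanishes at distance at least $1/n$ from $A$. The series $\sum_{n\ge0}g_n$ is a finite sum off $A$ and converges to $f$ on $A$. The convergence is uniform, so the sum is a continuous extension of $f$. Hence $E$ is an AR, which is a contradiction.
\end{proof}

\begin{defn}
Let $M$ be a compact metric space. By a \term{measure} on $M$ we always mean a finitely supported signed measure. If $F$ maps $M$ into a vector space, we write $F(\mu)=\sum_y\mu(y)F(y)$. A family of measures $(\mu_x)_{x\in M}$ is \term{continuous} if all its members are supported in one finite set and $x\mapsto\mu_x(y)$ is continuous for every $y$.
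\end{defn}

\begin{corollary}\label{families}
Let $F$ be a continuous map from $M$ into a metric linear space, and let $\eta>0$. If the closed linear span of $F(M)$ is admissible, there is a continuous family $(\mu_x)$ with $\norm{F(\mu_x)-F(x)}<\eta$ for all $x\in M$. If the closed absolutely convex hull of $F(M)$ is admissible, there is such a family with $\abs{\mu_x}(M)\le1$ for all $x$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{approx} to $A=F(M)$, with $D$ the linear span or the absolutely convex hull of $A$. Write $y_j=F(\nu_j)$, with $\abs{\nu_j}(M)\le1$ in the second case, and put $\mu_x=\sum_jt_j(F(x))\nu_j$.
\end{proof}

\section{Convex sets in unbounded topologies}

Throughout this section, $\tau$ is a Hausdorff locally convex-solid topology on a vector lattice $X$. For a $\tau$-continuous lattice seminorm $\rho$ and $u\in X_+$, the function $x\mapsto\rho(\abs{x}\wedge u)$ is subadditive and $u\tau$-continuous, and the sets where these functions are less than $1$ are a base at zero for $u\tau$. These sets need not be convex. The next lemma makes up for this by letting the truncation level depend on the point being averaged.

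\begin{lemma}\label{lattice}
Let $\rho$ be a lattice seminorm, $u\in X_+$ and $n\in\mathbb N$. If $w$ is a convex combination of $x,y_1,\dots,y_l\in X$, then
\[
\rho(\abs{w-x}\wedge u)\le
2\max_i\rho\bigl(\abs{y_i-x}\wedge(nu+\abs{y_i})\bigr)
+\rho\bigl(\tfrac2n\abs{x}\wedge u\bigr).
\]
\end{lemma}

\begin{proof}
For $y\in X$ we have $\abs{y-x}\le(\abs{y}-\abs{x})^++2\abs{x}$ and $(\abs{y}-\abs{x})^+\le\abs{y-x}\wedge\abs{y}$. Therefore
\begin{align*}
\abs{y-x}&=\abs{y-x}\wedge nu+(\abs{y-x}-nu)^+\\
&\le2\bigl(\abs{y-x}\wedge(nu+\abs{y})\bigr)+(2\abs{x}-nu)^+ .
\end{align*}
The last term does not depend on $y$. Take the convex combination of these inequalities, take the infimum with $u$, and use
$(2\abs{x}-nu)^+\wedge u\le\frac2n\abs{x}\wedge u$.
This last inequality holds for real numbers, and hence in every vector lattice.
\end{proof}

\begin{proposition}\label{partition}
Let $A$ be a paracompact subset of $(X,u\tau)$, and let $\mathcal U$ be a family of $u\tau$-open sets covering $A$. There are a locally finite partition of unity $(t_i)$ on $A$ and points $y_i\in A$ such that, for each $x\in A$, the convex hull of $\{x\}\cup\{y_i:t_i(x)>0\}$ lies in a member of $\mathcal U$.
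\end{proposition}

\begin{proof}
For each $z\in A$ choose a $\tau$-continuous lattice seminorm $\rho_z$ and $u_z\in X_+$ so that $\{w:\rho_z(\abs{w-z}\wedge u_z)<4\}$ lies in a member of $\mathcal U$. Choose $n_z>2\rho_z(z)$. Then
\[
V_z=\bigl\{x\in A:\rho_z(\abs{x-z}\wedge u_z)<1,\
\rho_z(\tfrac2{n_z}\abs{x}\wedge u_z)<1\bigr\}
\]
is a relatively open neighbourhood of $z$. Let $(W_j)$ be a locally finite open cover of $A$ with $W_j\subseteq V_{z_j}$, and write $\rho_j,u_j,n_j$ for the data at $z_j$. Each $y\in A$ has a relatively open neighbourhood $O_y$ which meets only finitely many $W_j$ and is so small that
\[
\rho_j\bigl(\abs{y-x}\wedge(n_ju_j+\abs{y})\bigr)<1
\quad\text{whenever }x\in O_y\text{ and }O_y\cap W_j\ne\varnothing .
\]
Take a locally finite partition of unity $(t_i)$ with $t_i$ vanishing off $O_{y_i}$.

Fix $x\in A$, and fix $j$ with $x\in W_j$. If $t_i(x)>0$ then $x\in O_{y_i}\cap W_j$. By Lemma~\ref{lattice}, every $w$ in the convex hull in question satisfies $\rho_j(\abs{w-x}\wedge u_j)<3$. Hence $\rho_j(\abs{w-z_j}\wedge u_j)<4$.
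\end{proof}

We use Hanner's criterion (see \cite{Hu}, Chapter IV). A metrizable space $C$ is an absolute neighbourhood retract if for every open cover $\mathcal U$ of $C$ there are a simplicial complex $N$, with the weak topology, and continuous maps $\kappa\colon C\to N$ and $g\colon N\to C$ such that $g\circ\kappa$ is joined to the identity by a homotopy each of whose tracks lies in a member of $\mathcal U$. A contractible absolute neighbourhood retract is an AR.

\begin{theorem}\label{positive}
Every convex subset $C$ of $(X,u\tau)$ is admissible. If $C$ is metrizable, it is an AR.
\end{theorem}

\begin{proof}
Let $A\subseteq C$ be compact, let $V$ be a neighbourhood of zero, and take an open neighbourhood $W$ of zero with $W-W\subseteq V$. Apply Proposition~\ref{partition} to the cover $\{a+W:a\in A\}$. Only finitely many $t_i$ are non-zero, and $f(x)=\sum_it_i(x)y_i$ satisfies $f(x)\in C$ and $f(x)-x\in V$.

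If $C$ is metrizable, apply Proposition~\ref{partition} with $A=C$ and an arbitrary open cover. Let $N$ be the nerve of the sets $\{t_i>0\}$, let $\kappa(x)$ have barycentric coordinates $t_i(x)$, and let $g$ be affine on simplices and send the vertex $i$ to $y_i$. The linear homotopy between $g\circ\kappa$ and the identity is as in Hanner's criterion. Finally, $C$ is contractible.
\end{proof}

In particular, the theorem applies to the $un$-topology of every Banach lattice. For the next corollary we recall two results. An infinite-dimensional compact convex AR in a metric linear space is homeomorphic to the Hilbert cube \cite{DT}. A convex subset of $L_0(P)_+$ which is bounded in probability is bounded in $L_1(Q)$ for some probability $Q$ equivalent to $P$; this is \cite{BS} Lemma 2.3.

\begin{corollary}\label{L1}
Let $P$ be a probability and let $K$ be a compact convex subset of $L_0(P)$. Suppose that $K\subseteq L_0(P)_+$, or that $K\subseteq L_1(Q)$ for some probability $Q$ equivalent to $P$. Then $K$ is an AR. If it is infinite-dimensional, it is homeomorphic to the Hilbert cube.
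\end{corollary}

\begin{proof}
Compact sets are bounded in probability, so the first case reduces to the second. The $un$-topology of $L_1(Q)$ is that of convergence in $P$-measure. Apply Theorem~\ref{positive} and \cite{DT}.
\end{proof}

\section{Measures which concentrate at every scale}

We now turn to the counterexamples. In a general metric linear space, an average of many small vectors can be large. An average is nevertheless controlled if, at every scale, the vectors fall into few clusters. The next proposition uses this to restate Proposition~\ref{nonadm} without reference to the linear structure. It is essential that the numbers $N_k$ are arbitrary and are given \emph{before} the scales $r_k$. We write $B(y,r)$ for a closed ball.

\begin{proposition}\label{obstruction}
Let $1\le N_1\le N_2\le\cdots$ be real numbers. There are a compact metric space $(M,d)$ and positive numbers $r_0,r_1,r_2,\dots$, with $r_k\to0$, for which the following situation cannot occur: $S\subseteq M$ is finite; for each $k\ge1$, $(\lambda_{k,x})_{x\in M}$ is a continuous family of positive measures of mass at most $N_k$; and for every $x\in M$ there is $y\in S$ such that
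\begin{equation}\label{heavy}
d(x,y)<r_0\qquad\text{and}\qquad
\lambda_{k,x}\bigl(B(y,r_k)\bigr)>1\quad\text{for all }k\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Take $E$, $M$ and $\eta_0$ from Proposition~\ref{nonadm}, and let $d(x,y)=\norm{x-y}$. Fix $m\ge1$ with $\sum_{k\ge m}2^{2-k}<\eta_0/2$, and put
\[
r_0=\frac{\eta_0}{2N_m},\qquad r_k=\frac{2^{-k}}{N_kN_{k+1}}\quad(k\ge1).
\]
Suppose that $S$ and $(\lambda_{k,x})$ are as described. Choose $n\ge m$ so that distinct points of $S$ are more than $2r_n$ apart. For $x\in M$ and $y\in S$ set
\[
v_x(y)=\bigl(r_0-d(x,y)\bigr)^+\prod_{k=1}^n\bigl(\lambda_{k,x}(B(y,r_k))-1\bigr)^+ .
\]
This is continuous in $x$, and $\sum_{y\in S}v_x(y)>0$ by \eqref{heavy}. Normalize $v_x$ to a probability $\nu_x$ on $S$ and put $f(x)=\sum_y\nu_x(y)y$. Then $f$ is a continuous map from $M$ into the span of $S$.

Fix $x$ and let $T$ be the support of $\nu_x$. For $m\le k\le n$, let $T_k$ be a maximal subset of $T$ whose points are more than $2r_k$ apart. The balls $B(y,r_k)$, $y\in T_k$, are disjoint and have $\lambda_{k,x}$-mass greater than $1$, so $T_k$ has at most $N_k$ points. By maximality there is $\pi_k\colon T\to T_k$ with $d(y,\pi_ky)\le2r_k$. Put $b_k=\sum_y\nu_x(y)\pi_ky$. The map $\pi_n$ is the identity, so $b_n=f(x)$.

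The vector $b_m-x$ is a convex combination of at most $N_m$ vectors of $F$-norm less than $r_0$. Hence $\norm{b_m-x}\le\eta_0/2$. For $m\le k<n$, the vector $b_{k+1}-b_k$ is a convex combination of the vectors $\pi_{k+1}y-\pi_ky$. There are at most $N_kN_{k+1}$ of these, each of $F$-norm at most $4r_k$, so $\norm{b_{k+1}-b_k}\le2^{2-k}$. It follows that $\norm{f(x)-x}<\eta_0$ for every $x\in M$. This contradicts Proposition~\ref{nonadm}.
\end{proof}

To use Proposition~\ref{obstruction} we must detect whether a measure is spread out at a given scale, with constants that do not depend on $M$ or on the scale. The following standard device will do this. The \term{mesh} of a partition of unity $(q_i)$ is the largest diameter of the sets $\{q_i>0\}$.

\begin{lemma}\label{sets}
Let $M$ be a compact metric space and $r>0$. There are a finite measure space $(\Sigma,ds)$, sets $A_x\subseteq\Sigma$ of measure $1$ for $x\in M$, and a measurable map $z\colon\Sigma\to M$ with finite range, such that:
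\begin{enumerate}
\item $x\mapsto\one_{A_x}$ is continuous from $M$ to $L_1(\Sigma)$;
\item if $s\in A_x$ then $d(x,z(s))\le r$;
\item if $A_x\cap A_y\neq\varnothing$ then $d(x,y)\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite partition of unity $(q_i)_{i\in I}$ of mesh at most $r$, and points $z_i$ with $q_i(z_i)>0$. Let $\Sigma=I\times[0,1]$ carry the product of counting measure and Lebesgue measure. Put $A_x=\{(i,t):t<q_i(x)\}$ and $z(i,t)=z_i$. The measure of $A_x\triangle A_y$ is $\sum_i\abs{q_i(x)-q_i(y)}$.
\end{proof}

\section{Compact convex sets and convergence in measure}

Roberts \cite{Roberts} constructed a compact convex set with no extreme points by means of \emph{needle points}; see also \cite{KPR}, Chapter 9. In $L_p$ these come from random variables of mean one which are small in probability, and whose independent copies have nearly constant averages. Nhu and Tri \cite{NT} showed that Roberts' method can produce absolute retracts. We replace the independent copies by a continuous random field over $M$, and multiply such fields over all scales. The product is close to $1$ at each point, but averaging destroys any part of a measure that is too spread out at some scale. What survives is controlled, and this will give compactness.

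\subsection{One scale}
Let $M$, $r$, $\Sigma$ and $A_x$ be as in Lemma~\ref{sets}. Fix $0<\varepsilon<1$ and put $R=e^{1/\varepsilon}$. Let $\Pi$ be a Poisson point process on $\Sigma\times[1,R]$ with the finite intensity
\[
d\omega=\varepsilon\,ds\,u^{-2}\,du .
\]
For bounded measurable $f$, write $\Pi(f)$ for the sum of $f$ over the points of $\Pi$. Recall that $\Pi(f)$ has mean $\int f\,d\omega$ and variance $\int f^2\,d\omega$, and that a set $D$ contains a point of $\Pi$ with probability at most $\omega(D)$; see \cite{Kingman}. Define
\[
Z(x)=\Pi\bigl(u\one_{A_x}(s)\bigr),\qquad x\in M .
\]
Then $Z(x)\ge0$, and
\begin{equation}\label{moments}
\E Z(x)=\varepsilon\log R=1,\qquad
\E(1-Z(x))^2\le R,\qquad
\mathbb P(Z(x)\ne0)\le\varepsilon .
\end{equation}
Also, $\E(Z(x)-Z(y))^2=\varepsilon(R-1)\int\abs{\one_{A_x}-\one_{A_y}}\,ds$, so $Z\colon M\to L_2$ is continuous.

\begin{lemma}\label{step}
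Let $\mu$ be a measure on $M$ with $\abs{\mu}(M)\le1$. There is a non-random function $w\colon M\to[0,1]$ such that:
\begin{enumerate}
\item if $w(y)>0$ then $R\,\abs{\mu}(B(y,r))>1$;
\item if the random variables $g(y)$ are jointly independent of $\Pi$ and $\E g(y)^2\le\beta^2$ for all $y$, then for $0<p<1$
\[
\E\Bigl\lvert\sum_y\mu(y)g(y)\bigl(1-Z(y)-w(y)\bigr)\Bigr\rvert^p
\le\beta^p\bigl(\varepsilon^{p/2}+\varepsilon^{1-p}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=\sum_y\abs{\mu(y)}\one_{A_y}$, so that $\int h\,ds\le1$, and let
\[
D=\{(s,u)\in\Sigma\times[1,R]:uh(s)\le1\}.
\]
Write $Z=Z'+Z''$, where $Z'$ is the contribution of the points of $\Pi$ in $D$ and $Z''$ is that of the other points. Set $w(y)=\E Z''(y)$. By \eqref{moments}, $0\le w\le1$ and $1-w=\E Z'$.

If $w(y)>0$, then $Rh(s)>1$ for some $s\in A_y$. By Lemma~\ref{sets}(3), $h(s)\le\abs{\mu}(B(y,r))$. This proves (1).

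The sum in (2) equals $-U-V$, where
\[
U=\sum_y\mu(y)g(y)\bigl(Z'(y)-\E Z'(y)\bigr),\qquad
V=\sum_y\mu(y)g(y)Z''(y).
\]
Let $h_g=\sum_y\mu(y)g(y)\one_{A_y}$. Minkowski's inequality gives $\E h_g(s)^2\le\beta^2h(s)^2$. Conditionally on $g$, the variable $U$ is $\Pi(uh_g\one_D)$ minus its mean. Therefore
\[
\E U^2=\varepsilon\iint_D\E h_g(s)^2\,du\,ds
\le\varepsilon\beta^2\int_{\{h>0\}}h(s)^2\,\frac{ds}{h(s)}\le\varepsilon\beta^2 ,
\]
and so $\E\abs{U}^p\le\beta^p\varepsilon^{p/2}$. Next, $V=0$ unless $\Pi$ has a point outside $D$, and
\[
\omega(D^c)\le\varepsilon\int_{\{h>0\}}\int_{1/h(s)}^\infty u^{-2}\,du\,ds\le\varepsilon .
\]
By independence, $\E\abs{V}\le\beta$. H\"older's inequality now gives $\E\abs{V}^p\le\beta^p\varepsilon^{1-p}$. Since $\abs{U+V}^p\le\abs{U}^p+\abs{V}^p$, (2) follows.
\end{proof}

\subsection{All scales}
Put $\beta_0=1$ and, for $k\ge1$,
\[
\varepsilon_k=(100\beta_{k-1})^{-3k},\qquad R_k=e^{1/\varepsilon_k},\qquad
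\beta_k=\beta_{k-1}R_k^{1/2}.
\]
Let $e_k(p)=\beta_{k-1}^p(\varepsilon_k^{p/2}+\varepsilon_k^{1-p})$. With $c=\min(p/2,1-p)$ we have $e_k(p)\le2\cdot100^{-3kc}$ as soon as $3kc\ge p$. Hence
\begin{equation}\label{errors}
\sum_{k\ge1}e_k(p)<\infty\quad(0<p<1),\qquad\qquad
\sum_{k\ge1}e_k(2/3)\le\frac2{99}<\frac1{10}.
\end{equation}
These are absolute constants, and $R_k\uparrow\infty$. We may therefore take $M$ and $r_0,r_1,\dots$ from Proposition~\ref{obstruction} with $N_k=R_k$.

For $k\ge1$, let $Z_k$ be the field constructed above with $r=r_k$ and $\varepsilon=\varepsilon_k$. We take the underlying Poisson processes to be independent and defined on the probability space $[0,1]$. Put
\[
G_0(x)=1,\qquad G_k(x)=\prod_{j=1}^k\bigl(1-Z_j(x)\bigr).
\]
By independence, $\E G_k(x)^2\le\beta_k^2$ and $G_k\colon M\to L_2$ is continuous. By independence, \eqref{moments} and H\"older's inequality,
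\[
[G_k(x)-G_{k-1}(x)]_p=\E\abs{G_{k-1}(x)}^p\,\E Z_k(x)^p
\le\beta_{k-1}^p\varepsilon_k^{1-p}\le e_k(p).
\]
Thus $(G_k)$ converges uniformly on $M$, in every $L_p$ with $0<p<1$, to a map $G$. This map is continuous into each of these spaces, and $[G(x)-1]_{2/3}<1/10$ for all $x$.

\begin{proposition}\label{field}
The map $G$ has the following properties.
\begin{enumerate}
\item The set $\{G(\mu):\abs{\mu}(M)\le1\}$ is totally bounded in $L_p$ for every $0<p<1$.
\item Suppose $\abs{\mu}(M)\le1$ and $[G(\mu)-G(x)]_{2/3}<1/10$ for some $x\in M$. Then $\abs{\mu}(H)>1/2$, where
\[
H=\{y\in M:R_k\,\abs{\mu}(B(y,r_k))>1\text{ for all }k\ge1\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\mu$ with $\abs{\mu}(M)\le1$, and fix $n\ge1$. Define non-random measures $\mu_n,\mu_{n-1},\dots,\mu_0$ as follows. Let $\mu_n=\mu$. Given $\mu_k$, let $w_k$ be the function that Lemma~\ref{step} provides for $\mu_k$ and $Z_k$, and put $\mu_{k-1}=w_k\mu_k$. Then $\abs{\mu_k}\le\abs{\mu}$ for all $k$, and
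\[
G_k(\mu_k)-G_{k-1}(\mu_{k-1})
=\sum_y\mu_k(y)G_{k-1}(y)\bigl(1-Z_k(y)-w_k(y)\bigr).
\]
Lemma~\ref{step}(2), with $g=G_{k-1}$, yields
\begin{equation}\label{descent}
[G_n(\mu)-G_m(\mu_m)]_p\le\sum_{k>m}e_k(p)\qquad(0\le m\le n).
\end{equation}

(1) Let $C_m$ be the closed absolutely convex hull of $G_m(M)$ in $L_2$. It is compact in $L_2$, hence in $L_p$, and it contains $G_m(\mu_m)$. Letting $n\to\infty$ in \eqref{descent}, we see that the distance in $L_p$ from $G(\mu)$ to $C_m$ is at most $\sum_{k>m}e_k(p)$. This bound does not depend on $\mu$ and tends to $0$ as $m\to\infty$.

(2) Choose $n$ so large that $[G_n(\mu)-G(\mu)]_{2/3}<1/10$ and $R_n\abs{\mu(y)}>1$ for every $y$ in the support of $\mu$. Suppose $\mu_0(y)\ne0$. For $k\le n$ we have $w_k(y)>0$, so $R_k\abs{\mu}(B(y,r_k))>1$ by Lemma~\ref{step}(1). For $k>n$ the same inequality follows from the choice of $n$. Hence $\mu_0$ is supported in $H$.

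The random variable $G_0(\mu_0)$ is the constant $\mu_0(M)$. Compare it successively with $G_n(\mu)$, $G(\mu)$, $G(x)$ and $1$. By \eqref{errors} and \eqref{descent}, we obtain $\abs{\mu_0(M)-1}^{2/3}<4/10$. Therefore $\abs{\mu}(H)\ge\mu_0(M)>1/2$.
\end{proof}

\begin{theorem}\label{main}
There is a symmetric convex set $K\subseteq L_0[0,1]$, compact in $L_p[0,1]$ for every $0\le p<1$, which is neither admissible nor an AR. In particular, $K$ is infinite-dimensional and is not homeomorphic to the Hilbert cube, or to any convex subset of a locally convex space.
\end{theorem}

\begin{proof}
Let $(q_i)_{i\in I}$ be a finite partition of unity on $M$ of mesh less than $r_0$, and define
\[
F(x)=\bigl(G(x),(q_i(x))_{i\in I}\bigr)\in L_p[0,1]\times\R^I .
\]
We regard this product as a closed subspace of $L_p[0,1]$, for all $0\le p<1$ at once, by placing the first factor on $[0,\frac12]$ and the second on step functions on $[\frac12,1]$. Let $K$ be the closure in $L_0$ of the absolutely convex hull of $F(M)$. For $0<p<1$, the closure of this hull in $L_p$ is compact by Proposition~\ref{field}(1). It is therefore closed in $L_0$, and so equals $K$. By compactness, all these topologies agree on $K$.

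Suppose that $K$ is admissible. Then it is admissible as a subset of $L_{2/3}$. Corollary~\ref{families} gives a continuous family $(\mu_x)$, supported in a finite set $S$, with $\abs{\mu_x}(M)\le1$ and
\[
[G(\mu_x)-G(x)]_{2/3}<\frac1{10},\qquad
\sum_{i\in I}\Bigl\lvert\int q_i\,d\mu_x-q_i(x)\Bigr\rvert<\frac12
\]
for all $x\in M$. Put $\lambda_{k,x}=R_k\abs{\mu_x}$. For each $k$, this is a continuous family of positive measures of mass at most $N_k=R_k$.

Fix $x$, and let $\varphi$ be the sum of those $q_i$ for which $q_i(x)>0$. Then $0\le\varphi\le1$, $\varphi(x)=1$, and $\varphi(y)=0$ whenever $d(x,y)\ge r_0$. The second inequality above gives $\int\varphi\,d\mu_x>1/2$. Hence
\[
\abs{\mu_x}\bigl(\{y:d(x,y)<r_0\}\bigr)>1/2 .
\]
By Proposition~\ref{field}(2), the set of $y$ such that $\lambda_{k,x}(B(y,r_k))>1$ for all $k\geq1$ also has $\abs{\mu_x}$-mass greater than $1/2$. The two sets must share a point of $S$, and this point satisfies \eqref{heavy}. Since $x$ was arbitrary, this contradicts Proposition~\ref{obstruction}.

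Thus $K$ is not admissible, and by Lemma~\ref{approx} it is not an AR. The last sentence of the theorem follows from Dugundji's theorem.
\end{proof}

\begin{remark}
The range of exponents is sharp. By Corollary~\ref{L1}, no compact convex subset of $L_0[0,1]$ which fails to be an AR can lie in $L_1$, even after an equivalent change of measure. Nor can it lie in the positive cone. One also cannot replace $L_p$ by $\ell_p$, since the coordinate functionals embed every compact convex subset of $\ell_p$ affinely into $\R^{\mathbb N}$.
\end{remark}

\section{Subspaces of $\ell_p$}

The spaces $\ell_p$ have Schauder bases, and every complete metric linear space with a Schauder basis is an AR by \cite{Dob}. We show that this property is not inherited by closed subspaces. The new difficulty is that Corollary~\ref{families} now gives no bound on $\abs{\mu_x}(M)$. We deal with it by discretizing $\mu_x$ at each scale and building the variation of the discretized measure into the $F$-norm.

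We need two classical facts about stable random variables; see \cite{KPR}. For $0<p<1$, the space $\ell_1^n$ embeds isometrically into $L_p[0,1]$ with its usual quasi-norm, and $\ell_p$ is isomorphic to a closed subspace of $L_0[0,1]$.

\begin{theorem}\label{subspace}
For every $0<p<1$, the space $\ell_p$ has a closed subspace $Y$ which is neither admissible nor an AR. In particular, $Y$ is a separable infinite-dimensional quasi-Banach space which is not homeomorphic to any Banach space.
\end{theorem}

\begin{proof}
\emph{The parameters.} For $k\ge1$ put $C_k=2^{k+2}$, and define $\theta_k$ and $N_k$ by
\[
\theta_k^{1-p}C_k=2^{-k-3},\qquad N_k=C_k^{1/p}/\theta_k .
\]
Take $M$ and $r_0,r_1,\dots$ from Proposition~\ref{obstruction}. For $k\ge1$ let $\Lambda_k=\sum_{j=0}^k2/r_j$, and choose $\gamma_k>0$ with
\begin{equation}\label{gamma}
\Lambda_k\gamma_kC_{k+1}^{1/p}\le2^{-k-3}.
\end{equation}
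In particular, $\gamma_k<r_k/2$ and $2\gamma_1/r_0\le1/16$. Let $\Sigma_k$, $A^k_x$ and $z_k$ be given by Lemma~\ref{sets} with $r=\gamma_k$.

Choose inductively finite partitions of unity $(f_i)_{i\in I_k}$ on $M$, with disjoint index sets, and points $c_i$ with $f_i(c_i)>0$, such that:
\begin{enumerate}
\item[(a)] the mesh of $(f_i)_{i\in I_k}$ is at most $\gamma_k$;
\item[(b)] $\bigl[\sum_{i\in I_k}f_i(x)\one_{A^k_{c_i}}\bigr]_p\le2$ for every $x\in M$;
\item[(c)] each $j\in I_{k+1}$ has a parent in $I_k$, and $f_i$ is the sum of the $f_j$ with parent $i$.
\end{enumerate}
Condition (b) holds for every partition of small enough mesh. Indeed, by Lemma~\ref{sets}(1) the sum in (b) is then uniformly close to $\one_{A^k_x}$ in $L_1(\Sigma_k)$, hence in $L_p(\Sigma_k)$, and $[\one_{A^k_x}]_p=1$. To obtain (c), multiply the $k$-th partition by one of small mesh and discard the zero functions. Note that $d(c_i,c_j)\le\gamma_k$ whenever $i\in I_k$ is the parent of $j$.

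\emph{The space.} For $a\in\R^{I_k}$ put
\[
\abs{a}_k=\Bigl(\sum_{i\in I_k}\abs{a_i}\Bigr)^p
+\Bigl[\sum_{i\in I_k}a_i\one_{A^k_{c_i}}\Bigr]_p .
\]
Let $\mathcal Z$ be the space of sequences $(a^k)\in\prod_k\R^{I_k}$ for which $\norm{(a^k)}=\sum_k2^{-k}\abs{a^k}_k$ is finite. Each $(\R^{I_k},2^{-k}\abs{\cdot}_k)$ is isometric to a finite-dimensional subspace of $(L_p,[\cdot]_p)$. Approximating a basis of this subspace by simple functions, we embed it in some $\ell_p^n$, changing the $F$-norm by a factor of at most $2$. Hence $\mathcal Z$ is isomorphic to a closed subspace of $\ell_p$.

Define $F\colon M\to\mathcal Z$ by $F(x)=(F_k(x))_k$, where $F_k(x)=(f_i(x))_{i\in I_k}$. By (b), $\abs{F_k(x)}_k\le3$, so $F$ is well defined and continuous. Let $Y$ be the closed linear span of $F(M)$.

Suppose that $Y$ is admissible. By Corollary~\ref{families} there is a continuous family $(\mu_x)$, supported in a finite set $S$, with $\norm{F(\mu_x)-F(x)}<4^{-p}/2$ for all $x$. Write $a_i(x)=\int f_i\,d\mu_x$. Then
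\begin{equation}\label{bounds}
\bigl\lvert(a_i(x))_{i\in I_k}\bigr\rvert_k\le3+2^k\le C_k,
\qquad\sum_{i\in I_1}\abs{a_i(x)-f_i(x)}\le\frac14 .
\end{equation}
Define
\[
\sigma_{k,x}=\sum_{i\in I_k}a_i(x)\delta_{c_i},\qquad
\lambda_{k,x}=\theta_k^{-1}\sum_{i\in I_k}\abs{a_i(x)}\delta_{c_i}.
\]
For each $k$, the measures $\lambda_{k,x}$ form a continuous family and have mass at most $N_k$. To contradict Proposition~\ref{obstruction}, it remains to find, for each $x$, a point $y\in S$ satisfying \eqref{heavy}. From now on $x$ is fixed, and we drop it from $a_i(x)$, $\sigma_{k,x}$ and $\lambda_{k,x}$.

\emph{Two estimates.} Let
\[
W_k=\{v\in M:\lambda_k(B(v,\gamma_k))>1\},
\]
and let $\varphi\colon M\to[0,1]$ be $\Lambda_k$-Lipschitz. By (c), each $a_i$ with $i\in I_k$ is the sum of the $a_j$ with parent $i$. Hence \eqref{gamma} and \eqref{bounds} give
\begin{equation}\label{next}
\Bigl\lvert\int\varphi\,d\sigma_{k+1}-\int\varphi\,d\sigma_k\Bigr\rvert
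\le\Lambda_k\gamma_k\sum_{j\in I_{k+1}}\abs{a_j}\le2^{-k-3}.
\end{equation}
We claim also that
\begin{equation}\label{light}
\Bigl\lvert\int\varphi\,d\sigma_k\Bigr\rvert\le2^{-k-2}
\qquad\text{if $\varphi$ vanishes on }W_k .
\end{equation}
Put $h=\sum_{i\in I_k}a_i\one_{A^k_{c_i}}$, so that $[h]_p\le C_k$. The sets $A^k_{c_i}$ have measure $1$, so by Lemma~\ref{sets}(2),
\[
\Bigl\lvert\int\varphi\,d\sigma_k-\int_{\Sigma_k}\varphi(z_k(s))h(s)\,ds\Bigr\rvert
\le\Lambda_k\gamma_k\sum_{i\in I_k}\abs{a_i}\le2^{-k-3}.
\]
If $\varphi(z_k(s))\ne0$, then $z_k(s)\notin W_k$, and therefore
\[
\abs{h(s)}\le\theta_k\lambda_k\bigl(B(z_k(s),\gamma_k)\bigr)\le\theta_k .
\]
The integral over $\Sigma_k$ is thus at most $\theta_k^{1-p}[h]_p\le2^{-k-3}$ in absolute value. This proves \eqref{light}.

\emph{The point $y$.} Put $W_0=\{x\}$ and, for $k\ge0$,
\[
\psi_k(v)=\bigl(1-2\dist(v,W_k)/r_k\bigr)^+,\qquad
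\Phi_k=\psi_0\psi_1\cdots\psi_k ,
\]
with $\psi_k=0$ if $W_k$ is empty. By (a) and \eqref{bounds},
\[
\int\Phi_0\,d\sigma_1\ge\sum_{i\in I_1}f_i(x)\psi_0(c_i)-\frac14
\ge1-\frac{2\gamma_1}{r_0}-\frac14>\frac12 .
\]
For $k\ge1$, both $\Phi_k$ and $\Phi_{k-1}-\Phi_k=\Phi_{k-1}(1-\psi_k)$ are $\Lambda_k$-Lipschitz with values in $[0,1]$, and the second vanishes on $W_k$. By \eqref{light} and then \eqref{next},
\[
\int\Phi_k\,d\sigma_{k+1}\ge\int\Phi_{k-1}\,d\sigma_k-3\cdot2^{-k-3}.
\]
It follows that $\int\Phi_k\,d\sigma_{k+1}>\frac12-\frac38>0$ for every $k$. The closures of the sets $\{\Phi_k>0\}$ are therefore non-empty. They are compact and decreasing, so they have a common point $y$. This point satisfies $\dist(y,W_k)\le r_k/2$ for all $k\ge0$, and in particular $d(x,y)<r_0$.

Let $k\ge1$. Since $\gamma_k<r_k/2$, there is $v\in W_k$ with $d(y,v)+\gamma_k\le r_k$. Thus $\lambda_k(B(y,r_k))>1$. Moreover, some $i\in I_k$ has $a_i\ne0$ and $d(c_i,y)\le r_k$. The function $f_i$ cannot vanish on all of $S$, so $\dist(y,S)\le r_k+\gamma_k$. Letting $k\to\infty$ gives $y\in S$. Hence $y$ satisfies \eqref{heavy}, and we have the required contradiction.

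So $Y$ is not admissible. By Lemma~\ref{approx} it is not an AR, and the last assertion follows from Dugundji's theorem.
\end{proof}

\begin{corollary}\label{L0sub}
For every $0\le p<1$, the space $L_p[0,1]$ has a closed subspace which is neither admissible nor an AR.
\end{corollary}

\begin{proof}
For $p>0$, $L_p[0,1]$ contains a closed copy of $\ell_p$. The space $L_0[0,1]$ contains a closed copy of $\ell_{1/2}$.
\end{proof}

\section{Minimal topologies and universal completions}

We return to the dichotomy of \cite{Tay} Lemma 7.4. The next theorem shows that, in the universal completion, atomicity can be read off from the homeomorphism types of the compact convex sets. It applies to the $un$-topology of an order continuous Banach lattice and to the unbounded absolute weak$^*$ topology of a dual Banach lattice. By Theorem~\ref{positive}, conditions (3)--(5) always hold in $(X,u\tau)$ itself, so they can be lost only on passing to the completion.

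\begin{theorem}\label{dichotomy}
Let $\tau$ be a Hausdorff locally convex-solid Lebesgue topology on a vector lattice $X$. Give $X^u$ its minimal topology, so that it is the completion of $(X,u\tau)$. TFAE:
\begin{enumerate}
\item $X$ is atomic;
\item Every infinite-dimensional metrizable compact convex subset of $X^u$ is homeomorphic to the Hilbert cube;
\item Every metrizable compact convex subset of $X^u$ is an AR;
\item Every compact convex subset of $X^u$ is admissible;
\item Every closed subspace of $X^u$ is admissible.
\end{enumerate}
\end{theorem}

\begin{proof}
If $X$ is atomic then so is $X^u$, and its minimal topology is locally convex by \cite{Tay} Lemma 7.4. Statements (2)--(5) then follow from the theorems of Keller, Dugundji and Schauder.

Suppose that $X$ is not atomic. By Theorem~\ref{main} and Corollary~\ref{L0sub}, it suffices to find a closed subspace of $X^u$ isomorphic to $L_0[0,1]$. Choose $e>0$ in $X$ which dominates no atom. Since $\tau$ is Hausdorff and locally convex-solid, there is a positive $\tau$-continuous functional $\varphi$ with $\varphi(e)>0$. As $\tau$ is Lebesgue, $\varphi$ is order continuous. It therefore extends to a positive order continuous functional on the order completion $X^\delta$; see \cite{AB2} Theorem 1.65.

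Let $e'$ be the component of $e$ in the carrier of this extension. Then $\varphi(e')=\varphi(e)>0$. The components of $e'$ form an atomless complete Boolean algebra, on which $\varphi/\varphi(e')$ is a strictly positive countably additive probability. This is the measure algebra of an atomless probability $P$. The band generated by $e'$ in $X^u$ is universally complete, has $e'$ as a weak unit, and has this algebra of components. Hence it is lattice isomorphic to $L_0(P)$.

By \cite{Tay} Proposition 5.12 and Theorem 6.4, the minimal topology of $X^u$ restricts to a minimal topology on this band. By uniqueness, the restriction is convergence in $P$-measure. Since $P$ is atomless, $L_0(P)$ contains a copy of $L_0[0,1]$. This copy is complete, and hence closed in $X^u$.
\end{proof}

The local convexity of $\tau$ was used only to produce a measure. This leaves the following problem.

\begin{question}
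Does Theorem~\ref{dichotomy} hold for every Hausdorff Lebesgue topology $\tau$?
\end{question}

\subsection*{Further remarks}
Theorems~\ref{main} and~\ref{subspace} depend on Cauty's theorem, through Proposition~\ref{nonadm}, and do not give a new proof of it. The proof of Proposition~\ref{obstruction} is a chaining argument of the kind familiar from probability. The idea of obtaining compactness by adding needle points one generation at a time is due to Roberts. What Lemma~\ref{step} adds is a version indexed continuously by an arbitrary compact metric space, with constants that depend neither on the space nor on the scale. This uniformity is what allows the numbers $N_k$ to be fixed before the scales $r_k$.

\end{document}
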